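\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\MO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\NE}{\overline{NE}}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Base point freeness for semi-log canonical pairs]{On base point freeness for semi-log canonical pairs in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a semi-log canonical pair of any dimension over any field of positive characteristic, and let $A$ be ample. We show that $K_X+A+B$ is semiample whenever it is nef. The result holds over a base and for real coefficients, and does not assume resolution of singularities. We also give a version for pairs with worse singularities. As applications, we obtain the contraction theorem for semi-log canonical pairs and a base point free theorem for families of such pairs in mixed characteristic.
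\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, a nef divisor of the form $K_X+A+B$, with $A$ ample, is semiample under mild conditions on $(X,B)$. This is due to Kawamata and Shokurov for klt pairs (see \cite{KM98}), and to Fujino \cite{Fuj14} for semi-log canonical pairs, the possibly reducible pairs which occur in moduli theory. The proofs depend on vanishing theorems which fail in characteristic $p$.

Cascini, Tanaka and Xu \cite[Theorem 1.1]{CTX15} obtained a special case in characteristic $p$: if $(X,B)$ is strongly $F$-regular and $K_X+A+B$ is strictly nef, then it is ample. Our purpose is to replace ``strongly $F$-regular'' by ``semi-log canonical'' and ``strictly nef'' by ``nef''.

\subsection{Semi-log canonical pairs}

\begin{thm}\label{t-main}
Let $f\colon X\to S$ be a projective morphism of schemes essentially of finite type over a field of characteristic $p>0$. Let $(X,B)$ be a semi-log canonical pair, where $B$ is an effective $\R$-divisor, and let $A$ be an $f$-ample $\R$-line bundle. If $K_X+A+B$ is $f$-nef, then it is $f$-semiample.
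\end{thm}

Strongly $F$-regular pairs are klt \cite{HW02}, and a strictly nef semiample divisor is ample. So Theorem \ref{t-main} contains \cite[Theorem 1.1]{CTX15}.

The other closely related results concern low dimensions. After Keel's work \cite{Keel99}, the base point free theorem for threefolds with $p>5$ was proven in \cite{BW17} for klt pairs and in \cite{Wal18} for log canonical pairs. See \cite{HW22} for $p=5$, and \cite{Qin26} for abundance on semi-log canonical threefolds. In dimension four, Waldron \cite{Wal26} proved the cone theorem and the existence of pl contractions for $\Q$-factorial pairs with $K_X+B$ numerically equivalent to an effective divisor, assuming $p>5$ and log resolutions.

Theorem \ref{t-main} is not a formal consequence of its normal case. Contracted fibres of the normalisation could be glued into infinite chains, or into cycles along which the line bundle has monodromy of infinite order. Both have to be excluded.

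\subsection{Pairs with worse singularities}

\begin{thm}\label{t-main2}
Let $(X,B)$ be a projective demi-normal pair over an algebraically closed field of characteristic $p>0$, which is semi-log canonical outside a closed subset $Z$. Let $A$ be an ample $\R$-line bundle such that $L=K_X+A+B$ is nef.
\begin{enumerate}
\item Assume that $L$ is a $\Q$-line bundle and that every $L$-trivial curve which meets $Z$ lies in $Z$. Then $L$ is semiample if and only if $L|_Z$ is semiample.
\item Assume that $L$ is strictly nef. Then $L$ is ample if and only if $L|_Z$ is ample.
\end{enumerate}
\end{thm}

Our main tool is Theorem \ref{t-reduce}, a valuative substitute for bend and break. From several valuations it produces a single valuation and a curve class, together with an upper bound for the log discrepancy. As in \cite{CTX15}, the trace of Frobenius replaces vanishing theorems. We apply it only to logarithmic forms, which it fixes, so no $F$-purity is needed. In Section \ref{s-normal} this tool bounds chains of $L$-trivial curves on a normal variety. In Section \ref{s-proof} it carries valuations across the conductor, which bounds such chains on $X$. The same bound on a $\mathbb P^1$-bundle over $X$ controls the monodromy. We conclude by Keel's theorem \cite{Keel99} and Koll\'ar's theorem on quotients \cite{Kol12}.

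Two further ideas come from elsewhere. Our definition of the log discrepancy of a real valuation is a form of Temkin's K\"ahler seminorm \cite{Tem16}; see \cite{Can17} for a definition through Frobenius. The filtration used in Theorem \ref{t-reduce} is the geodesic of filtrations from K-stability, and our inequality is analogous to the convexity results of \cite{BLXZ23}.

\subsection{Applications}

\begin{cor}\label{c-contr}
Let $(X,B)$ be a projective semi-log canonical pair over an algebraically closed field of characteristic $p>0$, and let $R$ be a $(K_X+B)$-negative extremal ray of $\NE(X)$. Then $R$ is spanned by a curve, and there is a morphism $g\colon X\to Y$ to a projective scheme, with $g_*\MO_X=\MO_Y$, which contracts exactly the curves whose class is in $R$.
\end{cor}

\begin{cor}\label{c-family}
Let $S$ be an excellent Dedekind scheme whose closed points have positive residue characteristic. Let $X\to S$ be projective and let $L$ be a relatively nef line bundle. Assume that each geometric fibre $X_{\bar s}$ has a boundary $B_{\bar s}$ such that $(X_{\bar s},B_{\bar s})$ is semi-log canonical and $L|_{X_{\bar s}}-(K_{X_{\bar s}}+B_{\bar s})$ is ample. Then $L$ is semiample over $S$.
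\end{cor}

All four results are proven in Section \ref{s-proof}.

\begin{rem}
We do not prove that the condition on curves in Theorem \ref{t-main2}(1) can be dropped. For klt pairs with $A$ only nef and big, Theorem \ref{t-main} applies when Kodaira's lemma gives a log canonical perturbation, for instance if $(X,B)$ is strongly $F$-regular or has a log resolution. We do not treat this variant otherwise.
\end{rem}

\section{Preliminary results}

\subsection{Notation and conventions}
Unless stated otherwise, $k$ is an uncountable algebraically closed field of characteristic $p>0$. A \emph{local model} is a reduced scheme $X$ which is projective over the local ring $\Lambda$ of a closed point of a $k$-scheme of finite type. The case $\Lambda=k$ is allowed. We write $X_0$ for the closed fibre. Curves always lie in $X_0$, and nefness, ampleness, $N_1(X)$ and $\NE(X)$ are relative to $\Lambda$. Until Section \ref{s-proof}, $X$ is a local model.

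A scheme is \emph{demi-normal} if it is $S_2$ and at worst nodal in codimension one \cite[1.41 and 5.1]{Kol13}. Inseparable nodes are allowed when $p=2$. A \emph{pair} $(X,B)$ consists of a demi-normal scheme and an effective $\R$-divisor containing no component of the conductor, such that $K_X+B$ is $\R$-Cartier. We ignore isolated points of $X$. On the normalisation, $K_X+B$ pulls back to $K_{\bar X}+\bar B$, where $\bar B$ contains the conductor with coefficient one. The pair is \emph{semi-log canonical} (slc) if every prime divisor over $(\bar X,\bar B)$ has non-negative log discrepancy. An $\R$-line bundle is \emph{semiample} if it is a non-negative combination of semiample line bundles.

Let $L$ be nef. For closed points we write $x\sim_Ly$ if $x=y$ or if $x$ and $y$ lie on a connected union of $L$-trivial curves. A subset of $X_0$ is \emph{saturated} if it is a union of equivalence classes.

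\subsection{Valuations}
In this subsection $X$ is normal and integral, with function field $K$ of transcendence degree $n$ over $k$, and $(X,B)$ is a pair.

Valuations are real valued, trivial on $k$ and centred on $X$. A valuation is \emph{divisorial} if it equals $c\ord_E$, with $c\in\Q_{\ge0}$ and $E$ a prime divisor over $X$. This includes the trivial valuation. A \emph{semivaluation} with support $\xi\in X$ is a valuation of the residue field of $\xi$, centred on $X$. It assigns to each effective Cartier divisor $D$ a value in $[0,\infty]$, which is infinite exactly when $\xi\in D$. The semivaluations form a compact space on which these values are continuous.

For a separating transcendence basis $g=(g_1,\dots,g_n)$ of $K/k$, put
\[
\omega_g=\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_n}{g_n},\qquad \Theta_g=\dv(\omega_g)+B.
\]
The \emph{log discrepancy} of a valuation $u$ is
\[
\ld(u)=\sup_g\,\bigl(-u(\Theta_g)\bigr)\in\R\cup\{\infty\}.
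\]
The form $\omega_g$ has at most a simple pole along any prime divisor $E$ over $X$, and has one for suitable $g$. So $\ld(\ord_E)$ is the usual log discrepancy, and every non-zero rational $n$-form $\omega$ satisfies
\begin{equation}\label{e-ld}
\ord_E(\dv(\omega)+B)+\ld(\ord_E)=\ord_E(\omega)+1.
\end{equation}

Let $S$ be a component of $B$ with coefficient one. We equip its normalisation $S^\nu$ with the different \cite[4.2]{Kol13}. If $g_1$ is a uniformiser along $S$ and $g_2,\dots,g_n$ lift a separating transcendence basis $g'$ of $k(S)$, then $\omega_g$ has residue $\omega_{g'}$. Hence
\begin{equation}\label{e-adj}
\Theta_g|_{S^\nu}=\Theta_{g'}.
\end{equation}

\begin{rem}\label{r-pole}
Let $\xi$ be a smooth point of $X$ near which $B$ is zero, or is a smooth prime divisor $S$ through $\xi$. Assume that $\xi$ is not the generic point of $X$ or of $S$. Take a regular system of parameters at $\xi$, including an equation of $S$ in the second case, and complete it to \'etale coordinates $g$. Then, near $\xi$, the divisor $-\Theta_g$ is effective and contains $\xi$.
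\end{rem}

\begin{lem}\label{l-lift}
Let $S$ be a prime divisor on a normal projective birational model of $X$, and let $u$ be a divisorial valuation of $k(S)$. There are divisorial valuations $u^{(j)}$ of $K$, for $j\ge1$, centred at the image of the centre of $u$, with the following properties.
\begin{enumerate}
\item For an effective Cartier divisor $D$, the sequence $u^{(j)}(D)-j\ord_S(D)$ is non-negative, non-decreasing and bounded. If $\ord_S(D)=0$, its limit is $u(D|_S)$.
\item If $S$ is a component of $B$ with coefficient one, then $\ld(u^{(j)})=\ld(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $u$ is trivial, take $u^{(j)}=j\ord_S$. Otherwise, lift a transcendence basis of the residue field of $u$ to $K$ and resolve the rational map which it defines. The centre of $u$ then has codimension two in the model. We localise there and use resolution of excellent surfaces \cite{Lip78}. We obtain a regular local ring with parameters $z_1,z_2$, such that $S=(z_1=0)$ and the crepant boundary is supported on $(z_1z_2=0)$. The monomial valuation with weights $j$ and $u(z_2|_S)$ has the required properties.
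\end{proof}

Izumi's theorem says that two divisorial valuations centred at the closed point of a normal excellent local ring are bounded by multiples of each other \cite{HS01}. By Lemma \ref{l-lift}, a divisorial valuation whose centre specialises to a closed point $x$ is bounded above by one centred at $x$. It is therefore bounded by a multiple of any divisorial valuation centred at $x$.

\begin{lem}\label{l-vx}
There is a constant $a_0\ge0$ such that each closed point $x$ is the centre of a divisorial valuation $v_x$ with $v_x(\m_x)\ge1$ and $\ld(v_x)\le a_0$.
\end{lem}

\begin{proof}
By noetherian induction, it suffices to treat the general points $x$ of a subvariety $V\subseteq X_0$. If $V=X$, take $\ord_x$. Otherwise choose a prime divisor $E$ on a model $Y$ which maps onto $V$. There is a closed point $y\in E$ over $x$ near which $Y$ and $E$ are smooth and the crepant boundary is a multiple of $E$. Then $\ld(\ord_y)=n-1+\ld(\ord_E)$.
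\end{proof}

We fix such valuations $v_x$.

\begin{defn}
Let $\nu=v_1+\dots+v_r$ be a sum of divisorial valuations, seen as a function on divisors. Let $u$ be a valuation and let $\gamma\in N_1(X)$. We say that $(u,\gamma)$ \emph{dominates} $\nu$ if
\[
u(D)+D\cdot\gamma\ge\nu(D)\quad\text{for every effective Cartier divisor }D.
\]
\end{defn}

Taking $D$ very ample and avoiding the centre of $u$, we see that $\gamma\in\NE(X)$.

\begin{lem}\label{l-curve}
For each closed point $y$ there is $\varepsilon_y>0$ with the following property. If $C$ is a curve through $y$ and $x\in C$ is a closed point, then
\[
\Bigl(Mv_x,\ \frac{[C]}{\varepsilon_y\mult_yC}\Bigr)\quad\text{dominates }v_y\text{ for }M\gg0.
\]
Consequently, if $x$ and $y$ lie on a connected union of curves, then $v_y$ is dominated by some $(Mv_x,\gamma)$, where $\gamma$ is a combination of these curves.
\end{lem}

\begin{proof}
The case $C=X$ is clear. Let $G$ be the Cartier divisor defined by $\m_y$ on the normalised blow-up of $y$. By Izumi's theorem there is a rational $\varepsilon_y>0$ such that the pull-back of every effective Cartier divisor $D$ is at least $\varepsilon_yv_y(D)G$.

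Let $\pi\colon Y\to X$ be the normalised blow-up of $\m_yI_C$, and let $E\subset Y$ be a prime divisor mapping onto $C$. Choose $H_Y$ very ample with $\MO_Y(H_Y+E)$ globally generated. Choose an effective $E'\sim H_Y+E$ which does not contain $E$. Then
\[
\pi^*D-\varepsilon_yv_y(D)G+\ord_E(D)(E'-E)
\]
is an effective $\Q$-Cartier divisor which does not contain $E$. We intersect it with a general complete intersection curve $\Gamma\subseteq E$ cut out by $|H_Y|$. If $e$ is the degree of $\Gamma\to C$, then $G\cdot\Gamma=e\mult_yC$. Thus
\[
e\,D\cdot C+\ord_E(D)\,H_Y\cdot\Gamma\ge e\,\varepsilon_y\mult_y(C)\,v_y(D).
\]
Since $\ord_E$ is bounded by a multiple of $v_x$, the first assertion follows. The second follows by applying it along a chain.
\end{proof}

\begin{rem}\label{r-ascent}
Log canonicity is preserved by passing to a $\mathbb P^1$-bundle and by extending a perfect ground field. Indeed, a divisorial valuation upstairs restricts to a divisorial valuation $c\ord_E$, by Abhyankar's inequality. It is then centred over the generic point of $E$, or of $X$ if $c=0$. There the crepant pair has simple normal crossings and coefficients at most one. Both operations commute with normalisation and preserve demi-normality, so they also preserve slc pairs.
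\end{rem}

\subsection{Base loci}
Here $X$ is any local model. Fix a very ample line bundle $H_0$, giving $X\subseteq\mathbb P=\mathbb P^r_\Lambda$, and let $H$ be a large multiple of $H_0$. By Fujita vanishing over a noetherian ring \cite[Theorem 1.5]{Keeler03}, we may assume that $H-H_0+P$ is $0$-regular for every nef line bundle $P$. Line bundles form a lattice in $N^1(X)$. So we may also assume that for each nef $\R$-line bundle $L$ and each $m\ge1$ there is a line bundle $N_m$ such that
\begin{equation}\label{e-Nm}
N_m-mL-H\quad\text{and}\quad mL+2H-N_m\quad\text{are ample.}
\end{equation}
Let $\Bs(x,c,m)$ be the base locus of $H^0(X,\m_x^c\otimes N_m)$. It lies in $X_0$, since $N_m$ is globally generated and $\m_x$ contains the maximal ideal of $\Lambda$.

\begin{lem}\label{l-base}
For each $c\ge1$ there is an integer $d=d(c)$ with the following property. Let $L$ be nef and let $m$ be sufficiently large in terms of $L$ and $c$. Then, for every closed point $x$, the set $\Bs(x,c,m)$ has at most $d$ irreducible components. Each has $H$-degree at most $d$, and $L$ is numerically trivial on it.
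\end{lem}

\begin{proof}
We first show that $X_0$, embedded by $H^0(X,N_m)\otimes_\Lambda k$, is cut out by quadrics (compare \cite{Mum70}). The bundle $N'=N_m-H_0$ is $0$-regular. Generators of $H^0(X,N')$ give a surjection $\MO_{\mathbb P}^{e}\to N'$ whose kernel $\mathcal K$ is $1$-regular. Hence $\mathcal K(1)$ is globally generated, and
\[
0\to H^0(\mathcal K(1))\to H^0(\MO_{\mathbb P}(1))^e\to H^0(X,N_m)\to0
\]
is exact. So $X_0$ is the linear section of the Segre variety $\mathbb P^r\times\mathbb P^{e-1}$ defined by $H^0(\mathcal K(1))$, as required.

Let $l$ bound the length of $\MO_X/\m_x^c$ for all $x$. Then $\Bs(x,c,m)$ is the intersection of $X_0$ with a linear space of dimension less than $l$. In that space it is cut out by at most $l^2$ quadrics. By B\'ezout's inequality \cite[Example 12.3.1]{Ful98}, the $N_m$-degrees of its components add up to at most $d=2^{l^2}$.

Let $W$ be a component of positive dimension and put $\zeta=H^{\dim W-1}\cdot W$. By \eqref{e-Nm}, we have $H\cdot\zeta\le d$ and $mL\cdot\zeta\le d$. The first inequality leaves finitely many possible numerical classes $\zeta$. The second then gives $L\cdot\zeta=0$ for $m\gg0$. As $L$ is nef, $L|_W\equiv0$.
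\end{proof}

Let $\mathcal R_d\subseteq X_0\times X_0$ be the set of pairs of points which lie on a connected effective cycle of pure dimension and $H$-degree at most $d$, on which $L\equiv0$. It is closed, because Chow varieties are proper, and it is contained in $\sim_L$. Its $j$-fold composite $\mathcal R_d^{\circ j}$ is also closed.

\subsection{A criterion for semiampleness}
We call a nef line bundle $L$ on a projective $k$-scheme $W$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] the relation $\sim_L$ is closed in $W\times W$, and
\item[(A2)] whenever $V\subseteq W$ is a subvariety of positive dimension and $L|_V$ is not big, the union of the $L$-trivial curves in $V$ is dense in $V$.
\end{enumerate}
Semiample line bundles are admissible.

Let $T=\Spec_W\bigoplus_{m\ge0}L^{\otimes m}$, and let $\pi\colon W'\to W$ be the $\mathbb P^1$-bundle obtained by adding a section $S_\infty$. If $S_0$ is the zero section, then $S_\infty\sim S_0+\pi^*L$, and $S_\infty$ is nef. We put
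\begin{equation}\label{e-Lprime}
L'=S_\infty+2\pi^*L.
\end{equation}

\begin{prop}\label{p-crit}
If $L'$ is admissible, then $L$ is semiample.
\end{prop}

\begin{proof}
An $L'$-trivial curve has degree zero on $S_0$ and on $S_\infty$, so these sections are saturated. Let $\mathcal R\subseteq T\times T$ be the union of $\sim_{L'}$ and $S_0\times S_0$. By (A1), it is a closed equivalence relation which is proper over $T$.

We prove by noetherian induction that $L|_V$ is semiample for every reduced closed subscheme $V\subseteq W$. This suffices by \cite[Lemma 1.4]{Keel99}. Keel's theorem \cite[Theorem 0.2]{Keel99} says that a nef line bundle is semiample if it is so on the closure of the union of the subvarieties on which it is not big. So we may assume that all components of $V$ have positive dimension and that $L$ is big on none of them. Since $S_\infty^2=S_\infty\cdot\pi^*L$, the bundle $L'$ is big on no component of $\pi^{-1}(V)$.

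Let $V_1$ be a general hyperplane section of $V$, and let $T_V$ and $T_1$ be the preimages of $V$ and $V_1$ in $T$. An $L'$-trivial curve in $\pi^{-1}(V)$ is not a fibre, so it meets $\pi^{-1}(V_1)$. By (A2) and properness, $\mathcal R\cap(T_V\times T_1)\to T_V$ is surjective.

By induction, $L|_{V_1}$ is semiample. Thus $Y=\Spec H^0(T_1,\MO_{T_1})$ is of finite type, and $\rho\colon T_1\to Y$ is proper and surjective with connected fibres. Each fibre lies in an $\mathcal R$-class, since a complete curve in $T$ which is not in $S_0$ is $L'$-trivial. So the image $Q\subseteq Y\times Y$ of $\mathcal R\cap(T_1\times T_1)$ is an equivalence relation. It is proper and affine over $Y$, hence finite. In characteristic $p$, a finite set theoretic equivalence relation has a geometric quotient \cite[Theorem 6]{Kol12}. That is, there is a finite surjection $Y\to Y/Q$ whose fibres are the classes. By Chevalley's theorem, $Y/Q$ is affine.

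Fix a closed point $z\in V$. The origin and a non-zero point of the fibre $T_z$ are not $\mathcal R$-equivalent, so they determine distinct points of $Y/Q$. Choose a regular function on $Y/Q$ separating these. It induces an $\mathcal R$-invariant function $h\colon T_V(k)\to k$. The graph of $h$ is the image of a morphism $\mathcal R\cap(T_V\times T_1)\to T_V\times\mathbb A^1$. It is therefore closed, and it is finite and bijective over $T_V$. Hence $h^{p^e}$ is regular on $T_V$ for some $e$. Write $h^{p^e}=\sum s_m$ with $s_m\in H^0(V,mL)$. As $h$ is not constant on $T_z$, we have $s_m(z)\ne0$ for some $m>0$.
\end{proof}

\section{Creating valuations with small log discrepancy}

In this section $(X,B)$ is a pair on a normal integral local model, with no condition on its singularities.

\subsection{Divisorial approximation}

\begin{prop}\label{p-approx}
Let $u$ be a valuation centred on an affine open set $U\subseteq X$, with $\ld(u)<\infty$. Given $\varepsilon>0$ and finitely many Cartier divisors $D_i$, there is a divisorial valuation $v$ centred on $U$ such that
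\[
\ld(v)<\ld(u)+\varepsilon\qquad\text{and}\qquad|v(D_i)-u(D_i)|<\varepsilon.
\]
In particular, if $(X,B)$ is log canonical on $U$, then $\ld(u)\ge0$.
\end{prop}

\begin{proof}
We may assume that $u$ is not trivial. After rescaling, we may assume that $u(h)=1$ for some $h\in K$. Fix a small $\delta>0$ and choose $g$ with $-u(\Theta_g)>\ld(u)-\delta$. Put $\partial_i=g_i\,\partial/\partial g_i$.

\medskip\noindent\emph{Step 1: Taylor coefficients at $u$.}
If $\partial_if\neq0$, then replacing $g_i$ by $f$ multiplies $\omega_g$ by $\partial_if/f$. By the choice of $g$,
\[
u(\partial_if)\ge u(f)-\delta\qquad\text{for all }f\in K.
\]
For $q=p^e$, write $f=\sum f_\alpha^qg^\alpha$ with $0\le\alpha_i<q$. Then
\begin{equation}\label{e-proj}
u(f_\alpha^qg^\alpha)\ge u(f)-n(q-1)\delta.
\end{equation}
For $e=1$ this holds because the projection onto $K^pg^\alpha$ is $\prod_i(1-(\partial_i-\alpha_i)^{p-1})$. The general case follows by induction on $e$.

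Let $\mathsf T\colon K\to K[[z_1,\dots,z_n]]$ be the $k$-homomorphism with $\mathsf Tg_i=g_i(1+z_i)$ and $\mathsf Tf\equiv f$ modulo $(z)$. Write $\mathsf Tf=\sum c_\beta(f)z^\beta$. If $|\beta|<q$, then $c_\beta(f)=\sum_\alpha\binom\alpha\beta f_\alpha^qg^\alpha$. Choosing $q\le p|\beta|$ in \eqref{e-proj} for $\beta\ne0$, we get
\begin{equation}\label{e-taylor}
u(c_\beta(f))\ge u(f)-np\delta|\beta|.
\end{equation}

Fix a rational number $\eta$ with $np\delta<\eta<2np\delta$. For a valuation $v'$, let $\mathcal B_{v'}$ be the Tate algebra of series $\sum c_\beta z^\beta$ over the completion of $(K,v')$ with $v'(c_\beta)+\eta|\beta|\to\infty$. It is complete for the Gauss valuation $v'_\eta=\min_\beta(v'(c_\beta)+\eta|\beta|)$. By \eqref{e-taylor}, the following holds for $v'=u$ and every $f\ne0$:
\begin{equation}\label{e-conv}
\mathsf Tf\in\mathcal B_{v'}\qquad\text{and}\qquad v'_\eta(\mathsf Tf-f)>v'(f).
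\end{equation}

\medskip\noindent\emph{Step 2: for fixed $f\neq 0$, condition \eqref{e-conv} holds whenever $v'$ is close to $u$ on a suitable finite subset of $K^*$.}
Choose $P\in k[g][Y]$ with $P(g,f)=0$ and $b:=P_Y(g,f)\ne0$. Let $f_M$ be the truncation of $\mathsf Tf$ in degrees at most $M$, and write
\[
Q(Y)=b^{-1}P\bigl(g(1+z),f_M+Y\bigr)=\sum Q_iY^i,\qquad Q_i\in K[z].
\]
As $M\to\infty$, each $Q_i$ converges in $\mathcal B_u$, with $Q_0\to0$ and $Q_1\to\mathsf Tb/b$. So we can choose first $\kappa>\max\{0,u(f)\}$ and then $M$ such that
\[
u_\eta(Q_0)>\kappa,\quad u_\eta(Q_1-1)>0,\quad u_\eta(Q_i)>-\kappa\ \ (i\ge2),\quad u_\eta(f_M-f)>u(f).
\]
These inequalities, and $\kappa>u(f)$, are strict and involve finitely many elements of $K$. They therefore persist for $v'$. Then $Y\mapsto Y-Q(Y)$ is a contraction of the set $\{Y\in\mathcal B_{v'}\mid Y(0)=0,\ v'_\eta(Y)\ge\kappa\}$. If $Y$ is its fixed point, then $f_M+Y$ is a root of $P(g(1+z),\cdot)$ with constant term $f$. Hence it equals $\mathsf Tf$, and \eqref{e-conv} follows.

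\medskip\noindent\emph{Step 3: on any finite set $\{f_l\}\subset K^*$, we can approximate $u$ by a divisorial valuation $v'$ centred on $U$.}
Let $m\gg0$ and $a_l=\lfloor mu(f_l)\rfloor$. The normalisation of
\[
\MO_X(U)\bigl[h,\ f_l^mh^{-a_l},\ f_l^{-m}h^{a_l+1}\bigr]
\]
lies in the valuation ring of $u$, so $h$ is not a unit in it. A height one prime containing $h$ gives a divisorial valuation $v'$ with $v'(h)=1$ and $|v'(f_l)-u(f_l)|\le1/m$.

\medskip\noindent\emph{Step 4: conclusion.}
The value of a valuation on a Cartier divisor depends continuously on its values on finitely many functions, as one sees by writing the divisor as a difference of globally generated ones. Let $\Sigma\subset K^*$ be a finite set containing such functions for the $D_i$ and for $\Theta_g$. We also include $h$, and generators of a $k$-algebra $\Omega$ of which $\MO_X(U)$ is a localisation. By Steps 2 and 3, there is a divisorial $v'$ centred on $U$, as close to $u$ on $\Sigma$ as we wish, which satisfies \eqref{e-conv} for all $f\in\Sigma$. Then $\mathsf T(K)\subseteq\operatorname{Frac}\mathcal B_{v'}$, and we define
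\[
v=v'_\eta\circ\mathsf T.
\]
By \eqref{e-conv}, $v=v'$ on $\Sigma$. Moreover $v'_\eta(\mathsf Tf-f)>0$ for all $f\in\Omega$. So $v$ and $v'$ have the same centre on $\Spec\Omega$, and $v$ is centred on $U$.

The field $K(z)\mathsf T(K)$ is finite over $K(z)$. On it, $v'_\eta$ has rational values and a residue field of transcendence degree $2n-1$. This field has transcendence degree $n$ over $\mathsf T(K)$, so the residue field of $v$ has transcendence degree at least $n-1$. Hence $v$ is divisorial \cite[Lemma 2.45]{KM98}.

Finally, $\mathsf T\circ\partial_i=(1+z_i)\frac{\partial}{\partial z_i}\circ\mathsf T$, and $\partial/\partial z_i$ lowers $v'_\eta$ by at most $\eta$ on $\operatorname{Frac}\mathcal B_{v'}$. So $v(\partial_if/f)\ge-\eta$ for all $f\in K^*$. Since $\omega_{g'}=\det(\partial_ig'_j/g'_j)\,\omega_g$ for every $g'$, we obtain
\[
\ld(v)\le-v(\Theta_g)+n\eta.
\]
Here $-v(\Theta_g)$ is arbitrarily close to $-u(\Theta_g)\le\ld(u)$, and $n\eta<2n^2p\delta$.
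\end{proof}

\subsection{Reducing a dominating pair}

\begin{thm}\label{t-reduce}
Let $\nu=v_1+\dots+v_r$ be a sum of divisorial valuations, dominated by $(u_0,\gamma_0)$. Let $G$ be an ample effective Cartier divisor whose support contains $B$ and the singular locus of $X$. Then $\nu$ is dominated by some $(u,\gamma)$ such that
\begin{align}
u(G)+G\cdot\gamma&\le u_0(G)+G\cdot\gamma_0,\label{e-size}\\
\ld(u)&\le\textstyle\sum_i\ld(v_i)+(K_X+B)\cdot\gamma.\label{e-key}
\end{align}
\end{thm}

\begin{proof}
We first assume that $B$ is a $\Q$-divisor. Put $a=\sum\ld(v_i)$ and $w_0(D)=u_0(D)+D\cdot\gamma_0$.

\medskip\noindent\emph{Step 1: a normed ring.}
Let $R=\bigoplus_MH^0(X,M)$, where $M$ runs over all Cartier divisors and $H^0(X,M)\subset K$. A non-zero element $s$ of degree $M$ has the effective divisor $D_s=\dv(s)+M$. For $D\ge0$, let $[D]$ be the function $1$ in degree $D$. Define
\[
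\mathcal F(s)=\sup\Bigl\{\min_j\nu(D_{s_j})\ \Big|\ s=\sum s_j\text{ with }s_j\neq0\text{ homogeneous}\Bigr\},\qquad\mathcal F(0)=\infty.
\]
By domination, $0\le\mathcal F(s)\le w_0(D_s)$ for homogeneous $s\neq 0$. So $e^{-\mathcal F}$ is a submultiplicative ultrametric norm on $R$.

Let $\mathcal M$ be the set of ring semivaluations $w\colon R\to[0,\infty]$ with $w\ge\mathcal F$. We write $w(D)=w([D])$. This is additive in $D$, and we extend it to effective $\Q$-Cartier divisors. A homogeneous $s\ne0$ differs from $[D_s]$ by a unit of $R$, so $w(s)=w(D_s)$. By \cite[Theorems 1.2.1 and 1.3.1]{Ber90}, $\mathcal M$ is compact and computes the spectral radius:
\[
\Phi(D):=\min_{w\in\mathcal M}w(D)=\lim_{l\to\infty}\frac1l\mathcal F([lD])\le w_0(D).
\]

\medskip\noindent\emph{Step 2: the trace of Frobenius.}
Let $g$ be a separating transcendence basis, and let $P$ be an effective Cartier divisor with $\dv(\omega_g)+P\ge0$. We claim that
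\begin{equation}\label{e-Phi}
\Phi(D+P+\Theta_g)+a\ge\Phi(D+P)\quad\text{for all effective Cartier }D.
\end{equation}
Let $\mathsf C$ be the Cartier operator on rational $n$-forms. It is additive and fixes $\omega_g$. For every prime divisor $E$ over $X$, a computation in local coordinates gives
\begin{equation}\label{e-cartier}
\ord_E(\mathsf C^e\omega)+1\ge\frac{\ord_E(\omega)+1}{q},\qquad q=p^e.
\end{equation}
Let $\lambda<\mathcal F([(q-1)(D+P)])$. We can write $1=\sum y_j$, with $y_j$ of degree $(q-1)(D+P)$ and $\nu(D_{y_j})\ge\lambda$. Put $\omega_j=\mathsf C^e(y_j\omega_g)$ and discard those which vanish. Then $\omega_g=\sum\omega_j$.

Since $\dv(y_j\omega_g)\ge-q(D+P)$, inequality \eqref{e-cartier} for the prime divisors of $X$ gives $\dv(\omega_j)+D+P\ge0$. Since $\omega_g$ has at most simple poles, \eqref{e-ld} and \eqref{e-cartier} give $v_i(\dv(\omega_j)+B)+\ld(v_i)\ge v_i(y_j)/q$. Hence
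\[
\nu\bigl(\dv(\omega_j)+B+D+P\bigr)+a\ge\lambda/q.
\]
Choose $l$ with $l\Theta_g$ Cartier, and expand $1=(\sum\omega_j/\omega_g)^l$. As $B\ge0$, each term is a section of $l(D+P+\Theta_g)$. We obtain $\Phi(D+P+\Theta_g)\ge\lambda/q-a$. Letting $q\to\infty$ proves \eqref{e-Phi}.

\medskip\noindent\emph{Step 3: choosing a point of $\mathcal M$.}
We claim that some $w\in\mathcal M$ satisfies $w(G)\le w_0(G)$ and
\begin{equation}\label{e-w}
w(P+\Theta_g)+a\ge w(P)\quad\text{for all }(g,P)\text{ as in Step 2}.
\end{equation}
These conditions are closed. So it suffices to satisfy \eqref{e-w} for finitely many $(g,P)$, together with $w(G)\le w_0(G)+\delta$ for a given $\delta>0$.

Let $D_1=G,D_2,\dots,D_s$ be effective Cartier divisors which include these $P$ and multiples of these $P+\Theta_g$. The function
\[
\Psi(\alpha)=\min_{w\in\mathcal M}\sum\alpha_iw(D_i),\qquad\alpha\in\R_{>0}^s,
\]
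is concave and homogeneous, and $\Psi(\alpha)\le\sum\alpha_iw_0(D_i)$. Choose a point $\alpha$ near $(1,0,\dots,0)$ where $\Psi$ is differentiable, and let $w$ attain the minimum at $\alpha$. Then $w(G)\le w_0(G)+\delta$, and the gradient of $\Psi$ at $\alpha$ is $(w(D_i))_i$. By homogeneity,
\[
\Psi(j\alpha+\beta)=j\Psi(\alpha)+\sum\beta_iw(D_i)+o(1)\qquad(j\to\infty),
\]
uniformly for bounded $\beta$. Applying \eqref{e-Phi} to $D=\sum\lfloor j\alpha_i\rfloor D_i$ and letting $j\to\infty$, we get \eqref{e-w}.

\medskip\noindent\emph{Step 4: conclusion.}
As $G$ is ample and $w(G)<\infty$, the homogeneous elements with $w=\infty$ are exactly those which vanish at a certain point $\xi\in X\setminus G$. For $s,s'$ of the same degree with $s'(\xi)\neq0$, put $u(s/s')=w(s)-w(s')$. This is a semivaluation with support $\xi$. It is non-negative on $\Lambda$, so it is centred on $X$.

For $s(\xi)\ne0$, the number $w(s)-u(D_s)$ depends only on the degree of $s$, and is additive in it. It extends to a linear function on Cartier divisors. This function is non-negative on very ample divisors, as we may choose $D_s$ avoiding the centre of $u$. So it is given by a class $\gamma\in\NE(X)$, and $w(D)=u(D)+D\cdot\gamma$.

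Suppose that $\xi$ is not the generic point of $X$. Take $g$ as in Remark \ref{r-pole}, and take $P$ equal to the polar divisor of $\omega_g$ near $\xi$. Then $w(P)=\infty$ and $w(P+\Theta_g)<\infty$, contradicting \eqref{e-w}. So $u$ is a valuation. As $w\ge\mathcal F$, the pair $(u,\gamma)$ dominates $\nu$. Now \eqref{e-w} reads $u(\Theta_g)+(K_X+B)\cdot\gamma+a\ge0$ for all $g$, which is \eqref{e-key}.

In general, $B$ is a convex combination of effective $\Q$-divisors $B_j$ with the same support, such that each $K_X+B_j$ is $\Q$-Cartier. The set $\mathcal M$ does not depend on the boundary. We impose \eqref{e-w} for all the $B_j$ at once in Step 3, and take the convex combination of the resulting inequalities for each $g$.
\end{proof}

\begin{rem}\label{r-nef}
Given a nef $\R$-line bundle $N$ and $\varepsilon>0$, we can also arrange that $N\cdot\gamma<N\cdot\gamma_0+\varepsilon$. Choose a $\Q$-line bundle $N'$ close to $N$ with $N'-N$ ample. Replace $G$ by $G+D$, where $D\in|jN'|$ avoids the centre of $u_0$. Then \eqref{e-size} gives $jN\cdot\gamma\le w_0(G)+jN'\cdot\gamma_0$, and we take $j\gg0$.
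\end{rem}

\subsection{Moving a valuation to the boundary}

\begin{prop}\label{p-transfer}
Assume that $X_0$ is connected. Let $S$ be a component of $B$ with coefficient one, and let $v$ be a divisorial valuation centred in $X_0$. Then there are a valuation $\bar u$ of $k(S)$, centred in the closed fibre of $S^\nu$, and a class $\gamma\in\NE(X)$ such that
\[
\ld(\bar u)\le\ld(v)+(K_X+B)\cdot\gamma\qquad\text{and}\qquad\bar u(D|_{S^\nu})+D\cdot\gamma\ge v(D)
\]
for every effective Cartier divisor $D$ which does not contain $S$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l-lift} to a divisorial valuation $u$ of $k(S)$ centred at a closed point. By Lemma \ref{l-curve} and Izumi's theorem, $v$ is dominated by some $(Mu^{(1)},\gamma_0)$, with $M$ a positive integer. Hence $(Mu^{(j+1)},\gamma_0)$ dominates $\nu_j=v+Mj\ord_S$.

Choose an ample effective Cartier divisor $G_1\not\supseteq S$, outside which $X$ and $S$ are smooth and $B=S$. Choose an ample effective Cartier divisor $G_2\supseteq S$, and put $G=G_1+G_2$. Since $\ld(\ord_S)=0$, Theorem \ref{t-reduce} and Lemma \ref{l-lift}(1) give $(u_j,\gamma_j)$ dominating $\nu_j$ such that
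\begin{gather}
u_j(G)+G\cdot\gamma_j\le Mj\ord_S(G_2)+O(1),\notag\\
-u_j(\Theta_g)\le\ld(v)+(K_X+B)\cdot\gamma_j\quad\text{for all }g.\label{e-uj}
\end{gather}
By domination, $u_j(G_2)+G_2\cdot\gamma_j\ge Mj\ord_S(G_2)$. So $u_j(G_1)$ and $G_1\cdot\gamma_j$ are bounded. Along a non-principal ultrafilter, $\gamma_j$ converges to a class $\gamma$, and $u_j$ converges to a semivaluation $\bar u$ with support $\xi\notin G_1$.

If $D\supseteq S$, then $u_j(D)\to\infty$ by domination. Thus $\xi\in S$. If $\xi$ were not the generic point of $S$, Remark \ref{r-pole} would give $g$ with $-u_j(\Theta_g)\to\infty$, contradicting \eqref{e-uj}. So $\bar u$ is a valuation of $k(S)$. The first inequality follows from \eqref{e-uj} and \eqref{e-adj}, and the second from domination. The second also shows that $\bar u$ is positive on the maximal ideal of $\Lambda$.
\end{proof}

\section{Trivial curves on normal pairs}\label{s-normal}

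\begin{prop}\label{p-normal}
Let $(X,B)$ be a pair on a normal local model, and let $L$ be a nef $\R$-line bundle. Assume that $(X,B)$ is log canonical outside a saturated closed set $Z\subseteq X_0$. Put $A=L-(K_X+B)$, and assume that $tA-4H$ is ample for some integer $t\ge1$.
\begin{enumerate}
\item There is an integer $d$, depending only on $(X,B)$, $H$ and $t$, such that $(x,y)\in\mathcal R_d^{\circ2d}$ whenever $x\notin Z$ and $x\sim_Ly$.
\item Let $V\subseteq X_0$ be a subvariety of dimension $r\ge1$ with $L^r\cdot V=0$. Then every closed point of $V\setminus Z$ lies on an $L$-trivial curve in $V$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $X$ is integral. Put $\theta=2^n$ and $b=2\theta(2a_0+1)$, and fix an integer $c\ge tb$. Let $d=d(c)$ and $m$ be as in Lemma \ref{l-base}. Let $\Sigma_x$ be the connected component of $\Bs(x,c,m)$ which contains $x$. All its closed points are equivalent to $x$. Fix $m_0\ge\max\{2m,b\}$ and put $m_j=(2\theta)^jm_0$.

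\medskip\noindent\emph{Claim 1. If $(u,\gamma)$ dominates $v_x$ and the centre of $u$ is not in $\Sigma_x$, then $(m_0L+A)\cdot\gamma\ge b$.}

Let $\mathfrak b\subseteq\m_x^c$ be the ideal which agrees with the base ideal near $\Sigma_x$ and is trivial elsewhere. Let $E$ be the Cartier divisor which it defines on its blow-up. Then $N_m-E$ is nef. Indeed, its sections generate it away from $\Bs(x,c,m)\setminus\Sigma_x$, and curves in that set do not meet $E$. As $N_m$ is ample on $X$ and $-E$ is relatively ample, $2N_m-E$ is ample. So, for $l\gg0$, some section of $\mathfrak b^l\otimes N_m^{\otimes2l}$ does not vanish at the centre of $u$. Domination and \eqref{e-Nm} give
\[
c\le2N_m\cdot\gamma\le(2mL+4H)\cdot\gamma\le t(m_0L+A)\cdot\gamma.
\]

\medskip\noindent\emph{Claim 2. Let $x\notin Z$ and $\Sigma_x\cap\Sigma_y=\emptyset$. If $(u,\gamma)$ dominates $v_x+\theta^{-j}v_y$ for some $j\ge0$, then $(m_jL+A)\cdot\gamma\ge b$.}

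We use induction on $j$. For $j=0$, apply Claim 1 to $x$ or to $y$. Suppose that $j\ge1$ and $(m_jL+A)\cdot\gamma<b$. By Theorem \ref{t-reduce} and Remark \ref{r-nef}, we may also assume that
\[
\ld(u)\le2a_0+(L-A)\cdot\gamma.
\]
By Claim 1, the centre of $u$ lies in $\Sigma_x$, which is disjoint from the saturated set $Z$. So $\ld(u)\ge0$ by Proposition \ref{p-approx}. As $L\cdot\gamma<b/m_j\le1$, we get $A\cdot\gamma\le2a_0+1$. Now $(\theta u,\theta\gamma)$ dominates $v_x+\theta^{1-j}v_y$, and
\[
(m_{j-1}L+A)\cdot\theta\gamma<\tfrac b2+\theta(2a_0+1)=b.
\]
This contradicts the inductive hypothesis.

\medskip
If $(Mv_x,\gamma)$ dominates $v_y$, then $((M+1)v_x,\theta^{-j}\gamma)$ dominates $v_x+\theta^{-j}v_y$. So, for $x$ and $y$ as in Claim 2, such a class $\gamma$ satisfies
\begin{equation}\label{e-growth}
(m_jL+A)\cdot\gamma\ge b\,\theta^j\qquad\text{for all }j\ge0.
\end{equation}
If $x\sim_Ly$, Lemma \ref{l-curve} provides such a $\gamma$ with $L\cdot\gamma=0$, and \eqref{e-growth} fails. Thus $\Sigma_x$ meets $\Sigma_y$. This proves (1).

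\medskip\noindent\emph{Claim 3. If all closed points of a curve $C$ are equivalent to $y$, then $L\cdot C=0$.}

For each closed point $x\in C$, choose $(Mv_x,\gamma_x)$ dominating $v_y$ with $L\cdot\gamma_x=0$. For any $m'$, a divisor $D\in|N_{m'}|$ which avoids $x$ has $v_y(D)\le2H\cdot\gamma_x$. Hence $x\in\Bs(y,c',m')$ for all $m'$ and all $c'>2H\cdot\gamma_x$. As $k$ is uncountable, one value of $c'$ works for infinitely many $x$. So $C\subseteq\Bs(y,c',m')$ for all $m'$, and Lemma \ref{l-base} gives the claim.

\medskip
To prove (2), suppose that $y\in V\setminus Z$ lies on no $L$-trivial curve in $V$. By Claim 3, each curve $C\subseteq V$ through $y$ contains a point $x\not\sim_Ly$. We may take $x\notin Z$, because the proof of Claim 3 still works if finitely many points of $C$ are omitted. Then $\Sigma_x\cap\Sigma_y=\emptyset$. Lemma \ref{l-curve} and \eqref{e-growth} give
\[
(m_jL+A)\cdot C\ge b\,\varepsilon_y\theta^j\mult_yC.
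\]
This bound for the Seshadri constant on $V$ implies $(m_jL+A)^r\cdot V\ge(b\varepsilon_y\theta^j)^r$. Since $L^r\cdot V=0$, the left hand side is $O((2\theta)^{j(r-1)})$. As $\theta>2^{r-1}$, this is impossible for $j\gg0$.
\end{proof}

\begin{cor}\label{c-poly}
Let $(X,B)$ be an slc pair on a local model, and let $A_0$ be ample. There are finitely many curves $C_i$ such that the following holds for every $\R$-line bundle $L$ with $L-(K_X+B+A_0)$ ample.
\begin{enumerate}
\item If $L$ is nef and not ample, then $L\cdot C_i=0$ for some $i$.
\item $L$ is nef if and only if $L\cdot C_i\ge0$ for all $i$.
\end{enumerate}
\end{cor}

\begin{proof}
We may pass to the normalisation. Choose $t$ with $tA_0-4H$ ample, and let $d$ be as in Proposition \ref{p-normal}. Let the $C_i$ represent the numerical classes of curves of $H$-degree at most $d$.

In (1), the Nakai--Moishezon criterion for $\R$-divisors \cite{Bir17} gives a subvariety $V$ with $L^{\dim V}\cdot V=0$. By Proposition \ref{p-normal}, there are two distinct equivalent points, and hence $\mathcal R_d$ is larger than the diagonal. Cutting by hyperplanes, we find an $L$-trivial curve of degree at most $d$. For (2), if $L$ is not nef, apply (1) to $L+\tau H$, where $\tau>0$ is the nef threshold.
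\end{proof}

\section{Proof of Theorems \ref{t-main} and \ref{t-main2}}\label{s-proof}

\subsection{Reduction to local models}

\begin{lem}\label{l-model}
Let $(X,B)$ and $X\to S$ be as in Theorem \ref{t-main}. Fix $s\in S$ and finitely many line bundles on $X$. There is an slc pair $(X',B')$ on a local model, which is normal if $X$ is normal, such that $X'_0$ and $X_s$ become isomorphic over a common field extension. Under this isomorphism, $K_X+B$ corresponds to $K_{X'}+B'$, and the given line bundles correspond to line bundles on $X'$.
\end{lem}

\begin{proof}
Localise at $s$. The data, including the normalisation of $X$, descend to $(X_1,B_1)$ over a local ring $\Lambda_1$ essentially of finite type over a finitely generated field. Here $\Lambda_1\to\MO_{S,s}$ is faithfully flat.

The condition $S_2$ descends. So does nodality in codimension one, since it means that the two conductor subschemes are generically reduced and that the map between them has degree two. Let $Y_1$ be a normal birational model of $\bar X_1$, and let $\sigma\colon Y\to Y_1$ be the normalisation of its base change. Over the regular locus of $Y_1$, the divisor $\sigma^*K_{Y_1}-K_Y$ is the conductor, which is effective. So a crepant coefficient greater than one on $Y_1$ would give one on $Y$. Hence $(X_1,B_1)$ is slc.

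Now $\Lambda_1$ is a local ring of a scheme $\mathcal S$ of finite type over $\mathbb F_p$. Embed its residue field in an uncountable algebraically closed field $k$. This defines a closed point of $\mathcal S\times_{\mathbb F_p}k$. Let $\Lambda$ be its local ring, and put $X'=X_1\times_{\Lambda_1}\Lambda$. The induced pair is slc by Remark \ref{r-ascent}.
\end{proof}

\subsection{Gluing}

\begin{thm}\label{t-local}
Let $(X,B)$ be a pair on a local model, and let $L$ be a nef line bundle such that $A=L-(K_X+B)$ is ample. Assume that $(X,B)$ is slc outside a saturated closed set $Z$ on which $L$ is semiample. Assume also that $Z=\emptyset$ or $\Lambda=k$. Then $L|_{X_0}$ is semiample.
\end{thm}

\begin{proof}
\emph{Step 1: it suffices to show that $L|_{X_0}$ is admissible for all such data.}
Form $\pi\colon X'\to X$ and $L'$ as in \eqref{e-Lprime}. Since $K_{X'}=\pi^*K_X-S_0-S_\infty$, the divisor
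\[
L'-(K_{X'}+\pi^*B)\sim_\R3S_\infty+\pi^*A
\]
is ample. The set $\pi^{-1}(Z)$ is saturated for $L'$, and $L'$ is semiample on it. By Remark \ref{r-ascent}, the hypotheses hold for $(X',\pi^*B)$ and $L'$. So the claim follows from Proposition \ref{p-crit}. Note that $X'$ is normal if $X$ is.

\medskip\noindent\emph{Step 2: the normal case.}
As $L|_Z$ is semiample, the restriction $\mathcal R_Z$ of $\sim_L$ to $Z$ is closed, and (A2) holds for subvarieties of $Z$. By Proposition \ref{p-normal}, the relation $\sim_L$ equals $\mathcal R_Z\cup\mathcal R_d^{\circ2d}$, and (A2) holds for the other subvarieties. This proves the theorem for normal $X$.

For a projective morphism of noetherian $\mathbb F_p$-schemes, a line bundle which is semiample on every fibre is relatively semiample \cite[Theorem 1.1]{CT20}. Together with Lemma \ref{l-model}, this shows that, for normal $X$, the bundle $L$ is semiample on all of $X$.

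\medskip\noindent\emph{Step 3: set-up for the general case.}
Let $\mu\colon\bar X\to X$ be the normalisation. By Step 2, $\mu^*L$ defines a contraction $\phi\colon\bar X\to Y$ over $\Lambda$, with connected fibres. Thus (A2) holds, and it remains to prove (A1).

Let $\Delta$ be the normalisation of the union of those components of the conductor of $\bar X$ which lie over separable nodes, and let $\iota\colon\Delta\to\bar X$ be the natural map. Exchanging branches gives an involution $\tau$ of $\Delta$ over $X$. A local generator of $\omega_X$ at such a node has opposite residues on the two branches. Hence $\tau$ preserves the different (cf.\ \cite[Proposition 5.12]{Kol13}), and so it preserves log discrepancies on $\Delta$.

Any two closed points of $\bar X$ over the same point $z\in X$ are linked by a finite sequence of pairs $(\iota(e),\iota(\tau e))$, with $e\in\Delta$. Indeed, the points over $z$ correspond to the components of $\Spec\widehat{\MO}_{X,z}$. This scheme is $S_2$, hence connected in codimension one \cite{Har62}. Two distinct components which meet in codimension one do so along a separable node. Its two branches specialise to points $e$ and $\tau e$ as required.

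Choose $t>0$ with $tA-2H$ ample, and an integer $c>ta_0$, where $a_0$ is the constant of Lemma \ref{l-vx} for $(\bar X,\bar B)$. Let $d=d(c)$ and $m$ be given by Lemma \ref{l-base}, applied on $X$ itself. By \eqref{e-Nm},
\begin{equation}\label{e-neg}
-t(K_{\bar X}+\bar B)-\mu^*N_m\quad\text{is $\phi$-ample.}
\end{equation}

Fix a closed point $x\notin Z$ and generators $s_1,\dots,s_l$ of $H^0(X,\m_x^c\otimes N_m)$. We call a divisorial valuation $v$ on a component of $\bar X$ or of $\Delta$ \emph{special} if
\[
v(s_i)>t\ld(v)\qquad\text{for all }i.
\]
Here $v(s_i)=\infty$ if $s_i$ vanishes on that component. We call a closed point $y\in Y$ \emph{marked} if some special valuation on $\bar X$ is centred in $\phi^{-1}(y)$. If $\mu(\bar x)=x$, then $v_{\bar x}$ is special, so $\phi(\bar x)$ is marked.

\medskip\noindent\emph{Step 4: if $e\in\Delta$ is a closed point and $y=\phi\iota(e)$ is marked, then so is $\phi\iota(\tau e)$.}
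Let $F_e$ be the connected component of $(\phi\iota)^{-1}(y)$ which contains $e$. It is the equivalence class of $e$ for the pull-back of $L$ to $\Delta$. This pull-back is $\tau$-invariant, so $\tau(F_e)=F_{\tau e}$.

Let $\Delta\to Y_\Delta\to Y$ be the Stein factorisation. Choose an \'etale neighbourhood $(Y',y')$ of $y$ such that the points of $Y_\Delta\times_YY'$ over $y'$ lie in distinct connected components. We change base to $\MO_{Y',y'}$. Then $\bar X$ becomes a normal integral local model with connected closed fibre $\phi^{-1}(y)$. One component of the base change of $\Delta$ has closed fibre exactly $F_e$. It is the normalisation of a boundary component $S$ of coefficient one. Log discrepancies of divisorial valuations are unchanged by this base change.

Apply Proposition \ref{p-transfer} to $S$ and to a special valuation $v$ centred in $\phi^{-1}(y)$. By \eqref{e-neg}, for each $s_i$ which does not vanish on $S$ we get
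\[
\bar u(s_i)-t\ld(\bar u)\ge v(s_i)-t\ld(v)-\bigl(\mu^*N_m+t(K_{\bar X}+\bar B)\bigr)\cdot\gamma>0.
\]
By Proposition \ref{p-approx}, there is a divisorial valuation which satisfies the same strict inequalities and is positive on generators of $\m_{y'}$. It gives a special valuation on $\Delta$ centred in $F_e$.

The sections $s_i$ come from $X$, so they are $\tau$-invariant. Applying $\tau$, we obtain a special valuation $u$ centred in $F_{\tau e}$. By Lemma \ref{l-lift}, $u^{(j)}$ is special for $j\gg0$. It is centred over $\phi\iota(\tau e)$, as required.

\medskip\noindent\emph{Step 5: conclusion.}
Every $L$-trivial curve in $X$ is the image of a curve in a fibre of $\phi$. By Steps 3 and 4, $\phi(\bar z)$ is therefore marked whenever $\mu(\bar z)\sim_Lx$. The class of $x$ does not meet $Z$. So a special valuation centred over it has $\ld(v)\ge0$, and its centre maps into $\Bs(x,c,m)$.

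Let $\mathcal E\subseteq X_0\times X_0$ be the union of $\mathcal R_d$ and the image of $\bar X_0\times_Y\bar X_0$. This closed, reflexive and symmetric relation generates $\sim_L$, and does not depend on $x$. View the class of $x$ as a connected graph with edges $\mathcal E$. We have shown that each vertex is adjacent to a point of $\Bs(x,c,m)$. That set has at most $d$ components, and any two points of one component are adjacent. So vertices at distance at least four cannot be adjacent to the same component, and the graph has diameter less than $4d$. Hence $\sim_L$ equals $\mathcal R_Z\cup\mathcal E^{\circ4d}$, which is closed.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t-main}]
Put $L=K_X+A+B$. If $L$ is a $\Q$-line bundle, we may replace it by a multiple. The result then follows from Lemma \ref{l-model}, Theorem \ref{t-local} and \cite[Theorem 1.1]{CT20}.

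In general, write $L=\sum_{i=1}^r\alpha_iL_i$ with line bundles $L_i$, and regard the points of $\R^r$ as $\R$-line bundles. Fix $s\in S$. By Lemma \ref{l-model} and Corollary \ref{c-poly}(2), there is a rational polytope $P_s\subset\R^r$ containing $\alpha$ such that, for all $M\in P_s$, the bundle $M$ is nef and $M-(K_X+B)$ is ample on $X_s$. By the rational case over $\MO_{S,s}$, the vertices of $P_s$ are semiample over a neighbourhood of $s$. Finitely many such neighbourhoods cover $S$. The intersection of the corresponding polytopes is a rational polytope which contains $\alpha$ and has $f$-semiample vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main2}]
We may extend the ground field and assume that it is uncountable. The ``only if'' statements are clear. Part (1) follows from Theorem \ref{t-local}, applied to a multiple of $L$. In (2), every closed set is saturated. By Proposition \ref{p-normal}(2) on the normalisation, $L^{\dim V}\cdot V>0$ for every subvariety $V\not\subseteq Z$. We conclude by the Nakai--Moishezon criterion \cite{Bir17}.
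\end{proof}

\begin{proof}[Proof of Corollary \ref{c-contr}]
We may assume that the ground field is uncountable. Choose $A_0$ ample such that $D=K_X+B+A_0$ is negative on $R$. Take the curves $C_i$ of Corollary \ref{c-poly}, and form the closed cone
\[
\mathcal C=\NE(X)_{D\ge0}+\sum\R_{\ge0}[C_i].
\]
If $\mathcal C\ne\NE(X)$, there is a nef, non-ample class $N$ which is positive on $\mathcal C\setminus\{0\}$. By Kleiman's criterion, $lN-D$ is ample for $l\gg0$. This contradicts Corollary \ref{c-poly}(1).

So $\mathcal C=\NE(X)$, and $R$ is spanned by one of the $C_i$. The cone generated by $\NE(X)_{D\ge0}$ and the classes $[C_i]\notin R$ has closed, strictly convex image in $N_1(X)/\R R$. Hence $R=\NE(X)\cap L^\perp$ for some nef $L$. Then $lL-(K_X+B)$ is ample for $l\gg0$. By Theorem \ref{t-main}, $L$ is semiample, and it defines $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-family}]
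By Theorem \ref{t-main}, $L$ is semiample on every fibre of positive characteristic. By Fujino's base point free theorem for slc pairs \cite{Fuj14}, it is semiample on the generic fibres of characteristic zero. Witaszek \cite{Wit21} proved that, over an excellent base, a line bundle is relatively semiample if it is so on $X_\Q$ and on every fibre of positive characteristic. The result follows.
\end{proof}

\end{document}
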